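\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}} \newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\Hy}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}} \newcommand{\cL}{\mathcal{L}}
\newcommand{\bs}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Complementary Series and Arithmeticity]{Complementary Series in
Congruence Covers and the Arithmeticity of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For congruence arithmetic hyperbolic $n$-manifolds, Bergeron and Clozel
proved that the small eigenvalues on functions take only the values
$j(n-1-j)$, and that there is a uniform spectral gap on forms below the
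middle degree. Every lattice, arithmetic or not, has congruence covers. We
show that both statements depend on arithmeticity.

We prove a converse to the first. For $n\geq 6$, a reflection group or a
hybrid lattice is arithmetic if and only if, up to commensurability, its
congruence covers have no eigenvalue in $(n-2,2n-6)$.

We also construct, for each $n\geq 6$, a closed hyperbolic $n$-manifold for
which the second statement fails in every degree $2\leq k<[n/2]$. The
eigenvalues of its congruence covers on $k$-forms become dense in an interval
$[0,\epsilon]$, although the covers of square-free level are expanders.
\end{abstract}

\maketitle

\section{Introduction}

Selberg \cite{Sel} showed that the first positive eigenvalue of a congruence
quotient of the upper half plane is at least $3/16$. For congruence quotients
of hyperbolic space $\Hy^n$, two refinements were proposed. Put
\[\rho=\frac{n-1}{2},\qquad \lambda_j=j(n-1-j).\]
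Burger, Li and Sarnak \cite{BLS} conjectured that the $\lambda_j$ are the only
eigenvalues on functions below $\rho^2$. Bergeron \cite{Ber} conjectured that
there is a uniform gap on differential forms.

Speh and Venkataramana \cite{SV} reduced the second conjecture to the middle
degree. They found discrete components in restrictions of complementary
series, and applied the method of Burger and Sarnak \cite{BS}. Bergeron and
Clozel then deduced the following from Arthur's classification.

\begin{theorem}[{\cite[Th\'eor\`emes 1.2 and 1.3]{BC}}]\label{BC}
Let $M$ be a congruence arithmetic hyperbolic $n$-manifold, not of
trialitarian type.
\begin{enumerate}
\item[(a)] The $L^2$ spectrum of $M$ on functions meets $[0,\rho^2-\frac14]$
only at points $\lambda_j$ with $0\leq j<\rho$.
\item[(b)] For $0\leq k\leq \frac n2-1$, the positive eigenvalues of $M$ on
$k$-forms are at least a constant $\epsilon(n,k)>0$.
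\end{enumerate}
\end{theorem}

Congruence subgroups $\Gamma(N)$ are defined for every lattice $\Gamma$ in
$O(n,1)$, $n\geq 4$ (see \S\ref{congruence}). The qualitative form of
Selberg's theorem does not need arithmeticity: by super-approximation
\cite{SGV}, the covers of square-free level always have a uniform gap on
functions. One may therefore ask whether Theorem \ref{BC} is also a property
of congruence covers in general. We show that it is not, and that part (a)
detects arithmeticity.\\

Let $\Sigma_k(X)$ be the spectrum of the Laplacian on coclosed $L^2$ forms of
degree $k$ on $X$. Let $\Sigma_k^\infty(\Gamma)$ be the set of $\mu$ whose
distance from $\Sigma_k(\Gamma(N)\bs\Hy^n)$ tends to zero as $N\to\infty$. It
is a closed set.

Our first result concerns the classical sources of non-arithmetic lattices in
high dimension. These are the reflection groups \cite{Vi} and the lattices
{\it with an arithmetic piece} (Definition \ref{piece}). The second class
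contains the hybrids of Gromov and Piatetski-Shapiro \cite{GPS}, their
variants \cite{GL}, and the inbred manifolds of \cite{Ag,BT}.

\begin{theorem}\label{criterion}
Let $\Gamma$ be a lattice in $O(n,1)$ which is commensurable with a
reflection group or has an arithmetic piece.
\begin{enumerate}
\item Suppose that $\Gamma$ is not arithmetic, and let
$1\leq c\leq \frac{n-3}{2}$. Then $\Sigma_0^\infty(\Gamma)$ meets
$(\lambda_c,\lambda_{c+1})$, and $\Sigma_c^\infty(\Gamma)$ meets
$(0,n-2c-2)$.
\item Fix $c$ with $1\leq c\leq \frac n2-2$. Then $\Gamma$ is arithmetic
{\bf if and only if} it is commensurable with a lattice none of whose
congruence covers has an eigenvalue on functions in
$(\lambda_c,\lambda_{c+1})$.
\end{enumerate}
\end{theorem}

For $c=1$ the interval in (2) is $(n-2,2n-6)$. The ``only if'' half of (2) is
Theorem \ref{BC}(a). Nothing else in this paper uses automorphic forms.

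The second result says that even the qualitative statement (b) can fail.

\begin{theorem}\label{nogap}
For every $n\geq 6$ there are a closed hyperbolic $n$-manifold
$\Gamma\bs\Hy^n$, with $\Gamma\subset GL_{n+1}(\Z[\sqrt2,\frac15])$, and a
number $\epsilon>0$ such that
\[[0,\epsilon]\subset\Sigma_k^\infty(\Gamma),\qquad
[\lambda_k,\lambda_k+\epsilon]\subset\Sigma_0^\infty(\Gamma)
\qquad(2\leq k<[n/2]).\]
In particular, in these degrees the smallest positive eigenvalue of
$\Gamma(N)\bs\Hy^n$ on $k$-forms tends to zero as $N\to\infty$. If $n$ is
even, this holds for $k=n/2$ as well.
\end{theorem}

\begin{remark}
In the notation of \cite{SV}, the complementary series $\widehat{\pi_u(k)}$
has eigenvalue $(\rho-k)^2-\rho^2u^2$ on coclosed $k$-forms. Thus Theorem
\ref{nogap} gives a whole interval of complementary series, ending at the
cohomological point $u=1-\frac{2k}{n-1}$, in the closure of the congruence
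spectrum.
\end{remark}

\begin{remark}
We do not know whether (b) can fail for $k=1$. Nor do we know whether Theorem
\ref{criterion}(1) holds for all non-arithmetic lattices.
\end{remark}

Earlier work on congruence covers outside the setting of arithmetic lattices,
such as \cite{SGV,Ma}, proves lower bounds for eigenvalues on functions. Our
results produce eigenvalues. The proofs have three steps.\\

(1) A non-arithmetic lattice has too few Hecke correspondences for the
restriction method of \cite{BS,SV}. The induction method of \cite{BLS} still
applies: the spectrum of the stabiliser of a subspace is approximated by
congruence covers. We allow this stabiliser to have infinite covolume, and we
compute the resulting discrete components on forms (Proposition
\ref{induction}).\\

(2) For Theorem \ref{criterion}, we find a subspace of codimension $c$ whose
stabiliser is strictly larger than a lattice in a hyperplane of that
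subspace, but is not a lattice itself. Its spectrum then contains a point with
non-integral exponent. Non-arithmeticity enters through the finiteness
theorem of Bader, Fisher, Miller and Stover \cite{BFMS}, which had been
proved for a large class of hybrids in \cite{FLMS}.\\

(3) For Theorem \ref{nogap}, we build a closed manifold containing a closed
totally geodesic submanifold of codimension two with {\bf infinite normal
holonomy}. Congruence covers of the manifold then induce cyclic covers of the
submanifold of unbounded degree, and cyclic covers have small eigenvalues
\cite{Ra}. The construction is a variant of inbreeding \cite{Ag,BT}, in which
the gluing map involves a rational rotation of infinite order.

\section{Preliminary Results and Notation}

\subsection{Subspaces and their stabilisers}

Let $V=\R^{n+1}$ carry a form $\ip{\cdot}{\cdot}$ of signature $(n,1)$. Let
$\Hy^n$ be one sheet of $\{\ip xx=-1\}$, and let $G\subset O(V)$ be its
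isometry group. The Laplacian is $\Delta=d\delta+\delta d\geq0$. Forms on a
quotient by a discrete group, possibly with torsion, are invariant forms
upstairs. Since the quotients are complete, $\Delta$ is essentially
self-adjoint on compactly supported forms.

A positive definite subspace $W\subset V$ of dimension $c$ determines the
totally geodesic subspace $Y_W=\Hy^n\cap W^\perp$ of codimension $c$. For a
discrete group $\Gamma\subset G$, put
\[\Gamma^W=\{\gamma:\gamma W=W\},\qquad
\Gamma_W=\{\gamma:\gamma|_W=1\}.\]
We write $\Gamma_e$ for the stabiliser of a vector $e$. We call $Y_W$ {\it
periodic} if $\Gamma^W\bs Y_W$ has finite volume. The group
$\Gamma^W/\Gamma_W\subset O(W)$ is the {\it normal holonomy} of $Y_W$.

An {\it admissible structure} is a form $V_F$ of $V$ over a totally real
field $F\subset\R$, on which $\ip{\cdot}{\cdot}$ is $F$-valued and is
definite at the other real places. The stabiliser $\Gamma_0\subset G$ of an
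$\cO_F$-lattice in $V_F$ is a {\it standard arithmetic lattice}. If $W$ is
defined over $F$ and $\dim Y_W\geq2$, then $(\Gamma_0)_W$ is a lattice on
$Y_W$. It is cocompact if $F\neq\Q$.

\begin{defn}\label{piece}
A lattice $\Gamma$ {\it has an arithmetic piece} if, for some admissible
structure, there are spacelike vectors $e,e'\in V_F$ such that the
hyperplanes $e^\perp$ and $e'^\perp$ are at positive distance, and $\Gamma$
contains subgroups of finite index in $(\Gamma_0)_e$ and $(\Gamma_0)_{e'}$.
\end{defn}

This is an invariant of commensurability. It holds when $\Gamma\bs\Hy^n$
contains a piece cut out of a standard arithmetic manifold along disjoint
totally geodesic hypersurfaces. Indeed, take for $e,e'$ the normals of two
distant boundary components of the universal cover of the piece.

\subsection{Congruence covers}\label{congruence}

Let $\Gamma\subset G$ be a lattice, $n\geq4$. By local rigidity (see
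\cite{GR} for the non-uniform case), there is a basis of $V$ in which
\[\Gamma\subset GL_{n+1}(\cO_K[1/D])\]
for a number field $K\subset \R$ and an integer $D$. For $N$ prime to $D$,
let $\Gamma(N)$ be the kernel of reduction modulo $N$. Our results on
non-arithmetic lattices hold for every such choice of basis. For a standard
arithmetic lattice we use a basis of $V_F$.

The next lemma is the principle of \cite{BLS}, stated for an arbitrary
lattice.

\begin{lemma}\label{limit}
Let $W\subset V$ be positive definite. If $\mu>0$ lies in
$\Sigma_k(\Gamma_W\bs\Hy^n)$, then $\mu\in\Sigma_k^\infty(\Gamma)$.
\end{lemma}

\begin{proof}
The space of vectors fixed by $\Gamma_W$ contains $W$ and is defined over
$K$. Choose a basis $w_i$ of it with coordinates in $\cO_K$. The group
\[\Gamma_N=\{\gamma\in\Gamma:\gamma w_i\equiv w_i \bmod N \text{ for all }i\}\]
contains $\Gamma_W$ and $\Gamma(N)$. An element outside $\Gamma_W$ lies in
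$\Gamma_N$ for only finitely many $N$. So a given compact subset of
$\Gamma_W\bs\Hy^n$ embeds in $\Gamma_N\bs\Hy^n$ for all large $N$.

Let $\eta>0$. Take a unit coclosed form in a small spectral subspace around
$\mu$, and approximate it in the graph norm of $\Delta$. This gives a smooth
compactly supported form $\alpha$ on $\Gamma_W\bs\Hy^n$ with
\[\|\alpha\|=1,\qquad\|(\Delta-\mu)\alpha\|<\eta,\qquad\|\delta\alpha\|<\eta.\]
For large $N$, view $\alpha$ as a form on $\Gamma_N\bs\Hy^n$. Write
$\alpha=\alpha'+\alpha''$, with $\alpha'$ coclosed and $\alpha''$ in the
closure of the exact forms. The Laplacian preserves this decomposition, so
\[\mu\|\alpha''\|^2=\|\delta\alpha\|^2-((\Delta-\mu)\alpha,\alpha'')
\leq\eta^2+\eta.\]
For small $\eta$ we get $\|\alpha'\|\geq\frac12$ and
$\|(\Delta-\mu)\alpha'\|<\eta$. Hence $\Sigma_k(\Gamma_N\bs\Hy^n)$ has a
point within $2\eta$ of $\mu$. The same is then true of the finite cover
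$\Gamma(N)\bs\Hy^n$.
\end{proof}

\subsection{Two theorems on lattices}

We use the following results.

\begin{theorem}[{\cite[Theorem 1.1]{BFMS}}]\label{finite}
A non-arithmetic hyperbolic orbifold of finite volume contains only finitely
many maximal proper totally geodesic subspaces of finite volume and of
dimension at least two.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.12]{BHW}}]\label{separable}
Let $Q$ be a convex cocompact subgroup of a cocompact standard arithmetic
lattice $\Gamma_0$. For every finite subset of $\Gamma_0\setminus Q$, some
subgroup of finite index in $\Gamma_0$ contains $Q$ and avoids that subset.
\end{theorem}

\section{Complementary Series Induced from a Subspace}

\subsection{A model on the light cone}

Let $\mathcal C\subset V$ be the open cone over $\Hy^n$. Its flat metric is
$-d\tau^2+\tau^2g_{\Hy^n}$. Let $E=\tau\partial_\tau$ be the Euler field,
$\cL$ the Lie derivative along $E$, and $\widetilde\delta$ the codifferential
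of the flat metric.

\begin{lemma}\label{cone}
Let $\alpha$ be a $k$-form on $\mathcal C$ with $\iota_E\alpha=0$,
$\widetilde\delta\alpha=0$ and $\widetilde\delta d\alpha=0$. Then its
restriction to $\Hy^n$ is coclosed, and on $\Hy^n$ we have
\[\Delta\alpha=-\cL(\cL+n-1-2k)\alpha.\]
\end{lemma}

\begin{proof}
The form $\alpha$ is a family $\alpha_\tau$ of forms on $\Hy^n$, and
$d\alpha=d\alpha_\tau+d\tau\wedge\partial_\tau\alpha_\tau$. The volume element
is $\tau^nd\tau\,d\mathrm{vol}$, and the inner product of $j$-forms tangent
to $\Hy^n$ is scaled by $\tau^{-2j}$. Integrate by parts against test forms
killed by $\iota_E$. The tangential components of $\widetilde\delta\alpha$ and
$\widetilde\delta d\alpha$ come out as $\tau^{-2}\delta\alpha_\tau$ and
\begin{equation}\label{polar}
\tau^{-2}\delta d\alpha_\tau+
\tau^{2k-n}\partial_\tau(\tau^{n-2k}\partial_\tau\alpha_\tau)
=\tau^{-2}\big(\delta d+\cL(\cL+n-1-2k)\big)\alpha_\tau.
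\end{equation}
Both vanish, which proves the lemma.
\end{proof}

\begin{proposition}\label{induction}
Let $W$ be positive definite of dimension $c$, let $m=n-c$, and let $\Lambda$
be a discrete group fixing $W$ pointwise. Suppose that $\rho<s<m-1$ and
$s(m-1-s)\in\Sigma_0(\Lambda\bs Y_W)$. Then
\[(s-k)(n-1-k-s)\in\Sigma_k(\Lambda\bs\Hy^n)\qquad(0\leq k\leq c).\]
\end{proposition}

For $k=0$ this is the computation behind \cite{BLS}. In the limiting case
$k=c$, $s=m-1$, the form built below is the familiar harmonic form dual to a
totally geodesic cycle (compare \cite{MP}).

\begin{proof}
Put $Y=Y_W$. Write the points of $\mathcal C$ as
\[x=R\,(y+u),\qquad R>0,\quad y\in Y,\quad u\in W,\quad |u|<1.\]
Then $E=R\partial_R$, and $\Lambda$ acts on $y$ alone. On $\Hy^n$ we have
$R=(1-|u|^2)^{-1/2}=\cosh t$, where $t$ is the distance to $Y$. The metric of
$\Hy^n$ is $R^2g_Y+g_B$, where $g_B\geq R^2|du|^2$ is the Klein metric on the
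unit ball $B$ of $W$.

Choose $\eta>0$ with $[s-\eta,s+\eta]\subset(\rho,m-1)$. The function
$z(m-1-z)$ is strictly decreasing on this interval. Let
$\mathcal E\subset L^2(\Lambda\bs Y)$ be the spectral subspace of $\Delta_Y$
for its range. By hypothesis $\mathcal E\neq0$. There is a self-adjoint
operator $S$ on $\mathcal E$ with
\[\|S-s\|\leq\eta,\qquad S(m-1-S)=\Delta_Y.\]

For $\phi\in\mathcal E$, define the smooth function
$\Phi(x)=(R^{-S}\phi)(y)$. It depends only on the projection of $x$ to
$W^\perp$. Formula (\ref{polar}), for functions on the cone over $Y$, shows
that $\widetilde\delta d\Phi=0$. Let $w_i=Ru_i$ be orthonormal linear
coordinates on $W$, and put
\[\omega=dw_1\wedge\cdots\wedge dw_k,\qquad
\alpha_\phi=-\iota_E\,d(\Phi\omega).\]
This form is $\Lambda$-invariant, and $\cL\alpha_\phi=\alpha_{(k-S)\phi}$.

We check the hypotheses of Lemma \ref{cone}. Clearly
$\iota_E\alpha_\phi=0$. As $\Phi$ is independent of the $w_i$, we have
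$\widetilde\delta(\Phi\omega)=0$. The flat Laplacian acts on coefficients, so
$\widetilde\delta d(\Phi\omega)=0$. The one-form dual to $E$ is closed, so
$\widetilde\delta$ anticommutes with $\iota_E$. Hence
$\widetilde\delta\alpha_\phi=0$. Finally $d\alpha_\phi=-d(\Phi'\omega)$, where
$\Phi'$ corresponds to $(k-S)\phi$, and so $\widetilde\delta d\alpha_\phi=0$.

Therefore $\alpha_\phi$ is coclosed on $\Hy^n$, and
\begin{equation}\label{intertwine}
\Delta\alpha_\phi=\alpha_{\mu(S)\phi},\qquad \mu(z)=(z-k)(n-1-k-z).
\end{equation}

It remains to estimate norms. Let $du_I=du_1\wedge\cdots\wedge du_k$, and let
$v$ be its contraction with $\sum u_i\partial/\partial u_i$. Then
$\omega=R^kdu_I+R^{k-1}dR\wedge v$ and $\iota_E\omega=R^kv$. This gives
\[\alpha_\phi=R^k\big((SR^{-S}\phi)\,du_I+d_Y(R^{-S}\phi)\wedge v\big).\]
On $\Hy^n$ we have $|du_i|\leq R^{-1}$, and one-forms on $Y$ have their
length divided by $R$. Thus
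\[|\alpha_\phi|\leq|SR^{-S}\phi|+k\,|d_Y(R^{-S}\phi)|_Y.\]
For fixed $u$, the right side has norm at most $CR^{\eta-s}\|\phi\|$ in
$L^2(\Lambda\bs Y)$. The integral
\[\int_0^\infty(\cosh t)^{m-2(s-\eta)}(\sinh t)^{c-1}\,dt\]
converges because $2(s-\eta)>n-1$. So $\|\alpha_\phi\|\leq C\|\phi\|$.

The two terms of $\alpha_\phi$ are pointwise orthogonal. Integrating the
first over $R\leq2$ gives $\|\alpha_\phi\|\geq C^{-1}\|\phi\|$. The constant
$C$ can be chosen independent of small $\eta$. By (\ref{intertwine}),
\[\|(\Delta-\mu(s))\alpha_\phi\|\leq C'\eta\,\|\alpha_\phi\|.\]
Letting $\eta$ tend to zero proves the proposition.
\end{proof}

\subsection{Two sources of complementary series}

The following lemma is a spectral form of the strict monotonicity of critical
exponents for divergent subgroups \cite{DOP}. We give a direct proof.

\begin{lemma}\label{strict}
Let $\Lambda$ be a discrete group of isometries of $Y=\Hy^m$, $m\geq4$, of
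infinite covolume. Let $Z\subset Y$ be a hyperplane whose stabiliser
$\Lambda'$ has finite covolume on $Z$, and suppose that
$\Lambda'\neq\Lambda$. Then $\Sigma_0(\Lambda\bs Y)$ meets $(0,m-2)$.
\end{lemma}

\begin{proof}
Let $t$ be the signed distance to $Z$, and $f=(\cosh t)^{2-m}$. Then
\[\Delta f=-f''-(m-1)\tanh t\,f'=(m-2)f.\]
Since $m\geq4$, both $f$ and $\nabla f$ are square integrable on
$\Lambda'\bs Y$. So the Rayleigh quotient of $f$ there is $m-2$.

For $\gamma\in\Lambda'\bs\Lambda$, put $f_\gamma=f\circ\gamma$, and let
$F=(\sum f_\gamma^2)^{1/2}$. Unfolding shows that the norm of $F$ on
$\Lambda\bs Y$ equals that of $f$ on $\Lambda'\bs Y$. Because
$|\nabla f|\leq(m-2)f$, the series and its gradient converge locally
uniformly. Lagrange's identity gives
\[F^2\Big(\sum|\nabla f_\gamma|^2-|\nabla F|^2\Big)
=\frac12\sum_{\gamma,\gamma'}
|f_\gamma\nabla f_{\gamma'}-f_{\gamma'}\nabla f_\gamma|^2.\]
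There are at least two cosets. The corresponding functions are not
proportional, as their maxima lie on different hyperplanes. So the right side
is positive on an open set, and the Rayleigh quotient of $F$ is less than
$m-2$.

Thus the bottom of the spectrum is less than $m-2$. If it is positive, we are
done. If it is zero, then it is not an eigenvalue, since the volume is
infinite. It is therefore not isolated in the spectrum, and again we are
done.
\end{proof}

\begin{theorem}\label{general}
Let $\Gamma\subset G$ be any lattice, and let $W$ be positive definite of
dimension $c\geq1$.
\begin{enumerate}
\item Let $c\leq\frac{n-3}2$. Suppose that $Y_W$ is not periodic. Suppose
also that $Y_W$ has a hyperplane $Z$ such that $\Gamma_W$ contains a lattice
on $Z$ but does not preserve $Z$. Then $\Sigma_0^\infty(\Gamma)$ meets
$(\lambda_c,\lambda_{c+1})$, and $\Sigma_c^\infty(\Gamma)$ meets
$(0,n-2c-2)$.
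\item Let $c<\frac{n-1}2$. Suppose that $\Gamma^W\bs Y_W$ is compact, and
that the normal holonomy of $Y_W$ is infinite and virtually abelian. Then for
some $\epsilon>0$,
\[[0,\epsilon]\subset\Sigma_c^\infty(\Gamma),\qquad
[\lambda_c,\lambda_c+\epsilon]\subset\Sigma_0^\infty(\Gamma).\]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $m=n-c$.

(1) Here $m\geq4$ and $m-2\geq\rho$. By Lemma \ref{strict}, there is
$s\in(m-2,m-1)$ with $s(m-1-s)\in\Sigma_0(\Gamma_W\bs Y_W)$. Apply
Proposition \ref{induction} and Lemma \ref{limit}, with $k=0$ and with $k=c$.
We get
\begin{equation}\label{points}
s(n-1-s)\in\Sigma_0^\infty(\Gamma),\qquad
(s-c)(m-1-s)\in\Sigma_c^\infty(\Gamma).
\end{equation}
Both expressions are strictly decreasing for $s\geq\rho$. At $s=m-1$ they
equal $\lambda_c$ and $0$. At $s=m-2$ they equal $\lambda_{c+1}$ and
$n-2c-2$.

(2) The holonomy group is finitely generated. So there is a subgroup $\Theta$
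of finite index in $\Gamma^W$, containing $\Gamma_W$, with
$\Theta/\Gamma_W\simeq\Z^b$ and $b\geq1$. By Floquet theory,
$\Sigma_0(\Gamma_W\bs Y_W)$ is the union of the spectra of the compact space
$\Theta\bs Y_W$ twisted by the unitary characters of $\Z^b$.

The lowest twisted eigenvalue depends continuously on the character, and
vanishes only for the trivial one. Hence $\Sigma_0(\Gamma_W\bs Y_W)$ contains
an interval $[0,\epsilon']$. As $m-1>\rho$, we get (\ref{points}) for all
$s<m-1$ close to $m-1$. Since the sets $\Sigma_k^\infty(\Gamma)$ are closed,
(2) follows.
\end{proof}

\section{Subspaces of Infinite Covolume}

In this section $\Gamma$ is a non-arithmetic lattice and
$1\leq c\leq\frac{n-3}2$.

\begin{lemma}\label{vectors}
Let $x\in\Hy^n$. There are non-zero vectors $v_1,\dots,v_p\in V$ with the
following property. If $Y_W$ is a proper periodic subspace of dimension at
least two passing through $x$, then $W$ contains one of the $v_i$.
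\end{lemma}

\begin{proof}
Such a $Y_W$ lies in a maximal proper periodic subspace $Y_{W'}$, and then
$W\supset W'\neq0$. By Theorem \ref{finite}, these maximal subspaces form
finitely many $\Gamma$-orbits. Each orbit is locally finite, because a totally
geodesic subspace of finite volume is properly immersed. So only finitely
many of them pass through $x$. Choose one non-zero vector in each
corresponding $W'$.
\end{proof}

\begin{proposition}\label{exists}
If $\Gamma$ is commensurable with a reflection group or has an arithmetic
piece, then some $W$ of dimension $c$ satisfies the hypotheses of Theorem
\ref{general}(1).
\end{proposition}

\begin{proof}
Suppose that $\Gamma_W$ contains a lattice on $Z$. Then $\Gamma_W$ preserves
$Z$ if and only if its limit set is $\partial Z$. The hypotheses are
therefore unchanged when $\Gamma$ is replaced by a commensurable lattice.\\

{\it Reflection groups.} We may assume that $\Gamma$ is generated by the
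reflections in a Coxeter polytope of finite volume. Let $Z=Y_L$ be the
subspace spanned by a face of codimension $c+1$. It is tiled by faces of
translates of the polytope. These have finite volume and fall into finitely
many orbits, so $Z$ is periodic. The group $\Gamma^L$ permutes the finitely
many mirrors containing $Z$, whose normals span $L$. Hence $\Gamma_L$ has
finite index in $\Gamma^L$, and is a lattice on $Z$.

Take $x\in Z$, and let $v_i$ be as in Lemma \ref{vectors}. By the Borel
density theorem, the unit normals of the mirrors do not lie in a finite union
of proper subspaces of $V$. So there is such a normal $u$ with
\[u\notin L,\qquad u\notin L^\perp,\qquad
\ip u{v_i}\neq0\quad(1\leq i\leq p).\]
Put $W=L\cap u^\perp$. It has dimension $c$, and $Z$ is a hyperplane of
$Y_W$. The group $\Gamma_W$ contains $\Gamma_L$ and the reflection in $u$.
This reflection does not preserve $L$, by the first two conditions. By the
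third, $W$ contains no $v_i$, so $Y_W$ is not periodic.\\

{\it Lattices with an arithmetic piece.} Let $e,e'$ be as in Definition
\ref{piece}. They span a plane of signature $(1,1)$, which meets $\Hy^n$ in
the common perpendicular of the two hyperplanes. Let $x$ be a point of this
line, and let $v_i$ be as in Lemma \ref{vectors}.

The space $U=\{e,e'\}^\perp$ is positive definite, is defined over $F$, and
has dimension $n-1>c$. Subspaces defined over $F$ are dense in its
Grassmannian. So we may choose $W\subset U$ of dimension $c$, defined over $F$
and containing no $v_i$. Then $Y_W$ passes through $x$ and is not periodic.

The group $\Gamma_W$ contains subgroups of finite index in
$(\Gamma_0)_{W+\R e}$ and $(\Gamma_0)_{W+\R e'}$. These are lattices on the
distinct hyperplanes $Z=Y_W\cap e^\perp$ and $Z'=Y_W\cap e'^\perp$ of $Y_W$.
Thus the limit set of $\Gamma_W$ is larger than $\partial Z$, and $\Gamma_W$
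does not preserve $Z$.
\end{proof}

\section{A Manifold with Infinite Normal Holonomy}

\subsection{The data}

Let $n\geq6$, $F=\Q(\sqrt2)$ and $\cO=\Z[\sqrt2]$. We use the admissible form
\[f=-\sqrt2\,x_0^2+x_1^2+\cdots+x_n^2\]
in a basis $b_0,\dots,b_n$. Let $\Gamma_0$ be a torsion-free principal
congruence subgroup of $SO(f,\cO)\cap G$. It is cocompact. Put
\[W_k=\mathrm{span}(b_{n-k+1},\dots,b_n),\qquad W=W_2,\qquad Y=Y_W.\]

Let $r$ be the identity on $W^\perp$ and the rotation
$\frac15\left(\begin{smallmatrix}3&-4\\4&3\end{smallmatrix}\right)$ on $W$.
It has infinite order, since its eigenvalue $(3+4i)/5$ is not an algebraic
integer. It commutes with every element of $G$ which fixes $W$ pointwise.

The integral orthogonal group of $-\sqrt2x_0^2+x_1^2$ is infinite, by
Dirichlet's unit theorem. So there is $h\in\Gamma_0$ which fixes
$b_2,\dots,b_n$ and translates the line $\ell=Y_{W_{n-1}}$ by a distance
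$T\geq2$. Put
\[g=hr,\qquad e_0=b_1,\qquad e_1=he_0,\qquad
P_i=\Hy^n\cap e_i^\perp,\qquad Z_i=P_i\cap Y.\]
The hyperplanes $P_0,P_1$ are orthogonal to $\ell$ and to $Y$. They cut out
of $\ell$ a segment $\sigma$ of length $T$. The element $g$ preserves $Y$ and
$\ell$, and sends $P_0$ to $P_1$ and $Z_0$ to $Z_1$.

We want a finite cover of $\Gamma_0\bs\Hy^n$ in which $g$ identifies the
images of $P_0$ and $P_1$, and in which $Y$ meets these images only along
$Z_0$ and $Z_1$. We first choose the stabilisers of the three subspaces.

\begin{lemma}\label{choice}
There are subgroups of finite index $\Lambda\subset(\Gamma_0)_W$ and
$A_i\subset(\Gamma_0)_{e_i}$ such that, with $C_i=\Lambda_{e_i}$, the
following hold.
\begin{enumerate}
\item $C_i\subset A_i$, $C_1=gC_0g^{-1}$ and $A_1=gA_0g^{-1}$.
\item The subspaces $\lambda Z_i$, indexed by $i\in\{0,1\}$ and
$\lambda\in\Lambda/C_i$, are pairwise at distance at least $T$.
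\item For each $i$, the subspaces $aZ_i$, $a\in A_i/C_i$, are pairwise at
distance at least $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the principal congruence subgroup of level $q$ in
$(\Gamma_0)_W$. For $\lambda\in\Lambda$, the number
$\ip{\lambda e_i}{e_j}\in\cO$ is congruent to $\ip{e_i}{e_j}$ modulo $q$. Its
Galois conjugate has absolute value at most $1$, because the conjugate form
is definite. Hence, if $q$ is large,
\[|\ip{\lambda e_i}{e_j}|\leq\cosh T\quad\Longrightarrow\quad
\ip{\lambda e_i}{e_j}=\ip{e_i}{e_j}.\]
If $i=j$, this equality forces $\lambda e_i=e_i$, by the Cauchy--Schwarz
inequality for the conjugate form. If $i\neq j$, it says that $\lambda Z_i$
and $Z_j$ are at distance $T$. In all other cases their distance exceeds $T$.
This proves (2). As $h$ normalises $\Lambda$ and $r$ centralises it, we have
$C_1=gC_0g^{-1}$.

The group $C_0$ acts cocompactly on $Z_0$. Choose a compact set
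$\Omega\subset Z_0$ with $C_0\Omega=Z_0$. By Theorem \ref{separable}, some
subgroup $\Gamma_1$ of finite index in $\Gamma_0$ contains $C_0$ and avoids
the finitely many $\gamma\notin C_0$ with $d(\gamma\Omega,\Omega)\leq T$. Put
\[A_0=(\Gamma_1\cap r^{-1}\Gamma_0r)_{e_0},\qquad A_1=gA_0g^{-1}.\]
Since $r$ is rational over $F$, the group $A_0$ has finite index in
$(\Gamma_0)_{e_0}$. It contains $C_0$, because $r$ centralises $C_0$. The
group $A_1$ lies in $(\Gamma_0)_{e_1}$ and is cocompact on $P_1$, so it has
finite index there. Statement (3) holds for $i=0$ by the choice of
$\Gamma_1$. It follows for $i=1$ on applying $g$.
\end{proof}

\subsection{A tree of subspaces}

Let $\mathcal T$ be the Bass--Serre tree of
\[\widetilde Q=A_0*_{C_0}\Lambda*_{C_1}A_1,\]
and let $Q$ be the image of $\widetilde Q$ in $\Gamma_0$. To the vertices
$\gamma A_i$ and $\gamma\Lambda$ attach the subspaces $\gamma P_i$ and
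$\gamma Y$. To the edge $\gamma C_i$ attach $\gamma Z_i$. Subspaces at
adjacent vertices meet orthogonally along the subspace of the edge. By Lemma
\ref{choice}, distinct edges at a vertex carry subspaces at distance at least
$T\geq2$. Let $X$ be the union of all the vertex subspaces.

The next lemma is a special case of the combination principle of
\cite{Gi,BaCo}. The right angles allow a short proof.

\begin{lemma}\label{tree}
Subspaces attached to distinct non-adjacent vertices are disjoint. The set
$X$ is quasi-convex.
\end{lemma}

\begin{proof}
Let $S_0,\dots,S_p$, $p\geq2$, be the subspaces along a path in $\mathcal T$
without backtracking. For $0<j<p$, let $[x_j,x_j']\subset S_j$ be the common
perpendicular from $S_{j-1}\cap S_j$ to $S_j\cap S_{j+1}$. Let $2a_j\geq2$ be
its length and $m_j$ its midpoint. Its perpendicular bisector $B_j$ in
$\Hy^n$ bounds closed half-spaces $H_j^-\ni x_j$ and $H_j^+\ni x_j'$.

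Consecutive subspaces meet orthogonally, so the segment is perpendicular to
$S_{j-1}$ and to $S_{j+1}$. Hence $S_{j-1}\subset H_j^-$ and
$S_{j+1}\subset H_j^+$, both at distance $a_j\geq1$ from $B_j$.

We claim that $H_j^-$ and $H_{j+1}^+$ are disjoint, at distance bounded below
by a positive constant. Put $x=x_j'$ and $x'=x_{j+1}$. Let $u$ be the unit
tangent at $x$ towards $m_j$, and $u'$ the unit tangent at $x'$ towards
$m_{j+1}$. The inward unit normals of the two half-spaces are
\[\nu=(\sinh a_j)\,x+(\cosh a_j)\,u,\qquad
\nu'=(\sinh a_{j+1})\,x'+(\cosh a_{j+1})\,u'.\]
The vector $u$ is orthogonal to the linear span of $S_{j+1}$, which contains
$x'$ and $u'$. Likewise $u'$ is orthogonal to $x$. Therefore
\[\ip\nu{\nu'}=\sinh a_j\,\sinh a_{j+1}\,\ip x{x'}\leq-\sinh^21<-1.\]
As $x$ lies in neither half-space, the claim follows.

So the $H_j^-$ increase with $j$, and the $H_j^+$ decrease. In particular
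$S_0\subset H_{p-1}^-$, which is disjoint from $S_p$. This proves the first
assertion.

Let $\pi_j$ be the orthogonal projection to $B_j$. A subspace or half-space
at distance at least $d>0$ from $B_j$ projects to a set whose diameter is
bounded in terms of $d$. This applies to $S_{j-1}$, whose projection contains
$m_j$. For $j\geq2$ it also applies to $H_{j-1}^-$, which contains $S_0$ and
the point $m_{j-1}$ of $S_{j-1}$. Hence $\pi_j(S_0)$ lies within a universal
distance $R_0$ of $m_j$. By symmetry, so does $\pi_j(S_p)$.

The map $\pi_j$ sends geodesic segments into geodesic segments. So a geodesic
from $y\in S_0$ to $y'\in S_p$ crosses each $B_j$ within $R_0$ of $m_j$. It
therefore stays within $R_0$ of the broken line $y,m_1,\dots,m_{p-1},y'$.
Each edge of this line joins points of two intersecting subspaces of $X$. As
hyperbolic triangles are thin, it lies at bounded distance from $X$. The last
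remark also covers the case $p\leq1$.
\end{proof}

By the lemma, distinct vertices carry distinct subspaces. So the stabilisers
in $Q$ of $P_i$ and $Y$ are exactly $A_i$ and $\Lambda$. The group $Q$ acts
cocompactly on the quasi-convex set $X$, and hence is convex cocompact.

Write $X=Q\Omega$ with $\Omega$ compact. By Theorem \ref{separable}, some
subgroup $\Gamma'$ of finite index in $\Gamma_0$ contains $Q$ and avoids the
finitely many $\gamma\notin Q$ with $\gamma\Omega\cap\Omega\neq\emptyset$.
Then
\[\gamma\in\Gamma',\quad\gamma X\cap X\neq\emptyset
\quad\Longrightarrow\quad\gamma\in Q.\]
Consequently $M'=\Gamma'\bs\Hy^n$ has the following properties.
\begin{itemize}
\item The manifolds $N_i=A_i\bs P_i$ are disjoint embedded two-sided
hypersurfaces of $M'$.
\item The manifold $Y'=\Lambda\bs Y$ is embedded in $M'$. It meets $N_i$
orthogonally, and exactly along $C_i\bs Z_i$.
\item The element $g$ induces an isometry $N_0\to N_1$ which carries
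$C_0\bs Z_0$ onto $C_1\bs Z_1$.
\item The interior of $\sigma$ projects to an arc of $Y'$ which misses
$N_0\cup N_1$. This follows from Lemma \ref{choice}(2).
\end{itemize}

\subsection{Regluing}

\begin{proposition}\label{holonomy}
There is a torsion-free cocompact lattice
$\Gamma\subset SO(f,\cO[\frac15])$ with the following property. For
$2\leq k\leq n-2$, the quotient $\Gamma^{W_k}\bs Y_{W_k}$ is compact, and the
normal holonomy of $Y_{W_k}$ contains $\langle r\rangle\simeq\Z$ with finite
index.
\end{proposition}

\begin{proof}
Cut $M'$ along $N_0$ and $N_1$. This leaves four boundary components
$N_i^\pm$, where $+$ denotes the side of $P_i$ towards which $h$ translates.
Using the isometry induced by $g$, glue $N_0^+$ to $N_1^-$ and $N_0^-$ to
$N_1^+$.

The element $g$ sends the positive side of $P_0$ to the positive side of
$P_1$. So the result is a closed hyperbolic manifold, with an atlas whose
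transition maps lie in
$\langle\Gamma',g\rangle\subset SO(f,\cO[\frac15])$. Let $M$ be the component
containing $\sigma$. Develop $M$ starting from the given position of
$\sigma$. Then $M=\Gamma\bs\Hy^n$ with
$\Gamma\subset SO(f,\cO[\frac15])$. The segment $\sigma$ closes up in $M$ to
a geodesic loop with holonomy $g$.

The submanifold $Y'$ meets the cuts orthogonally, in sets which correspond
under $g$. So it reglues to a closed totally geodesic submanifold. Along it
we may use charts which send it into $Y$, and the transition maps then lie in
$\langle\Lambda,g\rangle$. Its component containing $\sigma$ thus gives a
subgroup
\[\Theta\subset\Gamma\cap\langle\Lambda,g\rangle\]
which acts cocompactly on $Y$ and contains $g$.

Since $r$ centralises $\Lambda$ and $h$, every $\theta\in\Theta$ is uniquely
of the form $\theta_0r^j$, with $\theta_0\in(\Gamma_0)_W$ and $j\in\Z$. The
map $\theta\mapsto\theta_0$ is a homomorphism, and $\theta$ and $\theta_0$
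act alike on $Y$. Its image is cocompact on $Y$, and so has finite index in
$(\Gamma_0)_W$.

Let $\Theta_k$ be the inverse image of $(\Gamma_0)_{W_k}$. It preserves $W_k$
and acts cocompactly on $Y_{W_k}$. Hence it has finite index in
$\Gamma^{W_k}$. It acts on $W_k$ through powers of $r$. It contains $g$,
because $h$ fixes $W_k$ pointwise. So its image in $O(W_k)$ is exactly
$\langle r\rangle$.
\end{proof}

\section{The Main Theorems and Corollaries}

\begin{proof}[Proof of Theorem \ref{criterion}]
Part (1) follows from Proposition \ref{exists} and Theorem \ref{general}(1).

We prove (2). Suppose that $\Gamma$ is not arithmetic. Then (1) applies to
every lattice commensurable with $\Gamma$. For a lattice, the spectrum on
functions below $\rho^2$ consists of eigenvalues. So all congruence covers of
large level have an eigenvalue in $(\lambda_c,\lambda_{c+1})$.

Suppose that $\Gamma$ is arithmetic. Then it is commensurable with a standard
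arithmetic lattice. For reflection groups this is due to Vinberg \cite{Vi}.
If $\Gamma$ has an arithmetic piece, then $\Gamma\cap\Gamma_0$ contains
lattices on two distinct hyperplanes and so is Zariski dense. Two arithmetic
lattices with Zariski dense intersection are commensurable \cite[1.6]{GPS}.

Theorem \ref{BC}(a) therefore applies to a torsion-free congruence lattice
commensurable with $\Gamma$, and to all its congruence covers. Since
$c\leq\frac n2-2$, we have
\[\lambda_{c+1}=\rho^2-(\rho-c-1)^2\leq\rho^2-\tfrac14.\]
So none of these covers has an eigenvalue in $(\lambda_c,\lambda_{c+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nogap}]
Let $\Gamma$ be the lattice of Proposition \ref{holonomy}. For an integer
$k$, the condition $k<[n/2]$ is equivalent to $k<\frac{n-1}2$. So Theorem
\ref{general}(2) applies to $W_k$ for $2\leq k<[n/2]$, and gives the two
inclusions.

The covers are compact, so their spectra consist of eigenvalues. Every point
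of $(0,\epsilon]$ is a limit of these as $N\to\infty$. Hence the smallest
positive eigenvalue tends to zero. If $n$ is even, $d$ sends a coclosed
eigenform of degree $\frac n2-1$ with positive eigenvalue to a non-zero
eigenform of degree $\frac n2$ with the same eigenvalue.
\end{proof}

\begin{corollary}
Let $\Gamma$ be as in Theorem \ref{nogap}, and let $N$ run over the
square-free integers prime to $5$. The manifolds $\Gamma(N)\bs\Hy^n$ have a
uniform spectral gap on functions. They have no uniform gap on $k$-forms for
any $2\leq k<[n/2]$.
\end{corollary}

\begin{proof}
View $\Gamma$ as a subgroup of $GL_{2n+2}(\Z[\frac15])$. By the Borel density
theorem, the identity component of its Zariski closure maps onto each of the
two Galois conjugates of $SO(f)$. It is therefore semisimple. By \cite{SGV},
the Cayley graphs of the groups $\Gamma/\Gamma(N)$ are then expanders. By
\cite{Br}, this gives the gap on functions. The second assertion is Theorem
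\ref{nogap}.
\end{proof}

\begin{corollary}
Let $M$ be any closed hyperbolic $n$-manifold, $n\geq6$. Suppose that
infinitely many of its congruence covers have a common spectral gap on
$2$-forms. Then every closed totally geodesic submanifold of codimension two
in $M$ has finite normal holonomy.
\end{corollary}

\begin{proof}
Every subgroup of $O(2)$ is virtually abelian, so Theorem \ref{general}(2)
applies with $c=2$.
\end{proof}

\end{document}
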